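\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=0.94in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\sq}{\mathsf q}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Var}{\operatorname{Var}}

\title[Hydrodynamics without explicit invariant measures]{Quantitative hydrodynamic limit of attractive gradient systems without explicit invariant measures}
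\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the diffusive hydrodynamic limit, with an algebraic rate, for every finite-range, uniformly elliptic, attractive gradient particle system, in every dimension. The error is measured in Monge--Kantorovich distance and is uniform in time. We assume neither reversibility, nor isotropy, nor closeness to a solvable model, and nothing about the invariant measures. These are constructed and shown to be unique at each density. The main ingredient is a Krylov--Safonov type estimate for second class particles: discrepancies of opposite signs annihilate on the diffusive time scale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The coefficients of a hydrodynamic equation are averages under the invariant measures of the particle system. In diffusive scaling, the standard proofs start from a formula for these measures. Such a formula is available only when the jump rates satisfy algebraic identities, for instance detailed balance. This paper shows that, for attractive gradient systems, the hydrodynamic limit and an algebraic error estimate can be obtained with no information on the invariant measures. We first give an abstract convergence result and then verify its assumptions for particle systems.

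\subsection{State of the art}

The entropy method \cite{GPV} and the relative entropy method \cite{Yau} compare the law of the process with a product or Gibbs measure; see \cite{KL}. The quantitative results of \cite{JM,DMOW,FGW,LS} also require an explicit reference measure. So do the diffusive limits for attractive spin systems in \cite{FIS,FGHS}.

Our starting point is the work of Marahrens, Menegaki and Mouhot \cite{MMM}. They treat the hydrodynamic limit as a consistency--stability problem, in which stability is the $\ell^1$ contraction of an attractive dynamics. For the symmetric zero-range process they obtain, uniformly in time, the rates $N^{-1/6+0}$ in dimension one and $(\log N)^{-1/8+0}$ in dimension two. Their consistency estimate uses the product form of the equilibria, a spectral gap, the equivalence of ensembles and the recurrence of random walks.

Without explicit invariant measures, there is a general theory for one-dimensional attractive systems in \emph{hyperbolic} scaling \cite{Sep,BGRS,GS}. We know of no general counterpart in diffusive scaling. The question already arises for zero-range processes. The product form is in general lost when the rate function depends on the direction of the jump, or when particles jump in groups \cite{FGS}. Stationary states of anisotropic conservative dynamics are even expected to have correlations that decay only like $|x|^{-d}$ \cite{GLMS}.

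In this paper we consider all finite-range conservative dynamics built from monotone local maps, under two conditions: a second class particle is a martingale, and it is uniformly elliptic. The first is the gradient condition. In every dimension we prove that there is exactly one ergodic equilibrium at each density (Theorem~\ref{thm:eq}). We then prove that the process stays within $N^{-\alpha}$ of local equilibrium for all times, with a profile that solves an anisotropic nonlinear diffusion equation (Theorem~\ref{thm:main}). The initial profile may touch the vacuum. After an initial layer, the conclusion holds for arbitrary initial configurations with the right coarse-grained density.

The proof has three parts. First, two clouds of elliptic martingales cannot avoid each other, however their covariances depend on the environment (Proposition~\ref{prop:ann}). This replaces the spectral gap and both block estimates. Second, as a consequence, the noise has a negligible effect on Lipschitz observables (Proposition~\ref{prop:conc}). Third, the mean density is therefore an approximately contractive and weakly consistent scheme for an equation about whose diffusion matrix we only know upper and lower bounds. Such a scheme converges at an algebraic rate (Theorem~\ref{thm:abs}).

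Several ideas are borrowed. The annihilation of discrepancies and its link with Kruzhkov's inequalities are classical \cite{Lig,Rez}. The analytic input is Krylov's parabolic version \cite{Kry12} of the estimate of Fabes and Stroock \cite{FS}. Estimates for non-divergence equations are combined with concentration in stochastic homogenization, see \cite{AS}. In the abstract result we use Kuznetsov's method \cite{Kuz} in the kinetic form of Chen and Perthame \cite{CP}. Identifying a contractive dynamics from a family of special solutions is in the spirit of \cite{BGRS}.

The exponent $\alpha$ is small and not explicit, so we do not improve the known exponents for models with product equilibria. Non-gradient and degenerate systems are not covered.

\section{The general method}\label{sec:abs}

\subsection{Set up and notation}

Let $\T^d=\R^d/\Z^d$, and let $\|\cdot\|_1$ be the norm of $L^1(\T^d)$. Let $A$ be a Lipschitz map from $[0,M]$ to symmetric matrices, with $\lambda\le A'\le\Lambda'$ a.e.\ for some $\lambda,\Lambda'>0$. We consider
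\begin{equation}\label{eq:pde}
\partial_t\rho=\nabla^2:A(\rho)=\nabla\cdot\big(A'(\rho)\nabla\rho\big).
\end{equation}
A \emph{weak solution} is a distributional solution with values in $[0,M]$ that belongs to $C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1)$. One exists for every initial datum $g$ with values in $[0,M]$, by mollification of $A$ and compactness. The energy estimate gives $\|\rho_t-\int g\|_1\le Me^{-ct}$. Uniqueness is recovered in the proof below, and we denote the solution by $\rho^g$.

We write $[g]=1+\Lip(g)$. A \emph{test function} is a function $\varphi(t,x)$ such that
\[
\|\varphi\|:=\max_{i\le1,\ j\le3}\|\partial_t^i\nabla^j\varphi\|_\infty<\infty .
\]

\subsection{Abstract assumptions}

Fix $T\ge2$ and $\epsilon\in(0,1)$. To each Lipschitz $g:\T^d\to[0,M]$ is associated a measurable function $u^g:[0,T]\times\T^d\to[0,M]$, with the following properties.

\medskip\noindent\textbf{(A1) Regularity.} If $g$ is constant then $u^g\equiv g$. In general, $\|u^g(0)-g\|_1\le C_0[g]\epsilon$ and
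\[
\|u^g(t,\cdot+h)-u^g(t',\cdot)\|_1\le\|g(\cdot+h)-g\|_1+C_0[g]\big(|t-t'|^{1/3}+\epsilon\big).
\]

\noindent\textbf{(A2) Consistency.} If $\varphi(T)=0$, then
\[
\Big|\iint\big(u^g\partial_t\varphi+A(u^g):\nabla^2\varphi\big)+\int u^g(0)\varphi(0)\Big|\le\epsilon\|\varphi\|.
\]

\noindent\textbf{(A3) Stability.} If $u=u^g$, $v(t)=u^{g'}(t-s)$ with $s\ge0$, and $\varphi\ge0$ is supported in $(s,T)\times\T^d$, then
\[
\iint\big((u-v)_+\partial_t\varphi+(A(u\vee v)-A(v)):\nabla^2\varphi\big)\ge-\epsilon\|\varphi\|.
\]

Assumption (A3) contains no parabolic dissipation term, and $A'$ has no modulus of continuity. The usual error estimates therefore do not apply.

\subsection{The abstract approach}

\begin{theorem}[The abstract result]\label{thm:abs}
Under {\bf(A1)--(A3)}, there are $C,\alpha>0$, depending only on $d,\lambda,\Lambda',M,C_0$, such that
\[
\sup_{t\le T-1}\|u^g(t)-\rho^g_t\|_1\le C(T+[g])\,\epsilon^\alpha .
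\]
\end{theorem}

\begin{proof}
We may assume that $\epsilon$ is small. The plan is to recover the dissipation by applying (A3) to planar stationary solutions.

\smallskip\noindent\emph{Step 1. A linear form of the dissipation inequality.}
Let $u$ take values in $[0,M]$, let $\varphi\ge0$ be supported in $(0,T)\times\T^d$, let $I\subset[0,M]$ be an interval, and let $q\in\R^d$. Define
\begin{gather*}
m_\varphi(k)=\iint\big((u-k)_+\partial_t\varphi+(A(u\vee k)-A(k)):\nabla^2\varphi\big),
\qquad p_\varphi(k)=-\iint\one_{u>k}\nabla\varphi,\\
D_\varphi(I,q)=\iint\varphi\one_{u\in I}+\int_I\big(m_\varphi(k)\,q\cdot A'(k)q-2q\cdot A'(k)p_\varphi(k)\big)\dd k .
\end{gather*}
For an integer $L$, we call $u$ \emph{$L$-dissipative} if
\[
|m_\varphi(0)|\le1/L,\qquad m_\varphi\ge-1/L,\qquad D_\varphi(I,q)\ge-1/L
\]
for all $I$, all such $\varphi$ with $\|\varphi\|\le L$, and all $q\in L^{-1}\Z^d$ with $|q|\le L$.

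For a weak solution $\rho$ we have $m_\varphi(0)=0$. By the chain rule, $m_\varphi(k)\dd k$ is the image under $\rho$ of the measure $\varphi\,\nabla\rho\cdot A'(\rho)\nabla\rho\dd t\dd x$. Hence, with $A'=A'(\rho)$,
\[
D_\varphi(I,q)=\iint\varphi\one_{\rho\in I}\big(1+(q\cdot A'q)(\nabla\rho\cdot A'\nabla\rho)-2q\cdot A'\nabla\rho\big)\ge0
\]
by Cauchy--Schwarz. So weak solutions are $L$-dissipative for every $L$.

\smallskip\noindent\emph{Step 2. Comparison of dissipative functions.}
Let $\delta$ be small, and let $u,\tilde u$ be $L$-dissipative with $L\ge\delta^{-d-10}$. Let $\varphi^{t,x}$ be the translates of a standard mollifier of scale $\delta$, supported in $(t,t+\delta)\times B_\delta(x)$. Set
\[
J(t)=\int_{\T^d}\iint\varphi^{t,x}(z)\varphi^{t,x}(z')\,|u(z)-\tilde u(z')|\dd z\dd z'\dd x .
\]
We claim that
\begin{equation}\label{eq:J}
J'(t)\le C\delta\qquad(0<t<T-\delta).
\end{equation}

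Write $m,p$ for $m_\varphi,p_\varphi$ with $\varphi=\varphi^{t,x}$. Let $\sigma$ be the law of $u$ under $\varphi^{t,x}$, and $f(t,x,k)=\sigma((k,M])$. Tildes refer to $\tilde u$. Then
\[
\nabla f=p,\qquad\partial_tf=A'(k):\nabla^2f+\partial_km,\qquad J=\iint(f+\tilde f-2f\tilde f)\dd k\dd x.
\]
Since $m(M)=\tilde m(M)=0$, it follows that
\begin{equation}\label{eq:Jprime}
J'=\int_{\T^d}\Big(m(0)+\tilde m(0)-2\Big[\int\tilde m\dd\sigma+\int m\dd\tilde\sigma-2\int p\cdot A'\tilde p\dd k\Big]\Big)\dd x .
\end{equation}

Fix $(t,x)$. As a function of $k$, $m$ has supremum and Lipschitz constant $O(\delta^{-2})$, and $p$ has supremum and total variation $O(\delta^{-1})$. Partition $[0,M]$ into intervals $I$ of length about $\delta^6$. Put $m_I=\sup_Im+2\delta\ge\delta$ and $A_I=\int_IA'$. Let $p_I$ be a value of $p$ on $I$, and $V_I$ the variation of $p$ on $I$. Use $D_\varphi(I,q)\ge-1/L$ with $q=p_I/m_I+O(1/L)$, so that $|q|\le C\delta^{-2}$. This gives
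\[
\sigma(I)\ge\frac{p_I\cdot A_Ip_I}{m_I}-C\big(\delta^4V_I+L^{-1}\big).
\]
Multiply by $\tilde m_I\le C\delta^{-2}$, add the symmetric inequality and sum over $I$:
\[
\sum_I\big(\tilde m_I\sigma(I)+m_I\tilde\sigma(I)\big)
\ge\sum_I\Big(\frac{\tilde m_I}{m_I}\,p_I\cdot A_Ip_I+\frac{m_I}{\tilde m_I}\,\tilde p_I\cdot A_I\tilde p_I\Big)-C\delta
\ge2\sum_Ip_I\cdot A_I\tilde p_I-C\delta .
\]
The first and last sums differ by $O(\delta)$ from the corresponding integrals in \eqref{eq:Jprime}. This proves \eqref{eq:J}.

For two weak solutions we may let $\delta\to0$, which gives $L^1$ contraction and uniqueness. Contraction bounds the space translates of $\rho^g$. Mollifying the equation at scale $|t-t'|^{1/3}$ then bounds its time translates. Thus $\rho^g$ satisfies (A1) with $\epsilon=0$.

\smallskip\noindent\emph{Step 3. Planar data.}
Suppose that $g$ is a function of $n\cdot x$, with $n\in\Z^d\setminus\{0\}$. We claim that
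\begin{equation}\label{eq:planar}
\int_0^1\|u^g(t)-\rho^g_t\|_1\dd t\le C[g]\epsilon^{1/8}.
\end{equation}
Put $Y=u^g-\rho^g$ and $Z=|n|^{-2}\,n\cdot(A(u^g)-A(\rho^g))n$, so that $YZ\ge\lambda Y^2$. A bar denotes averaging over the translations $h$ with $n\cdot h\in\Z$, followed by an even mollification in space at scale $\epsilon^{1/4}$. By (A1),
\[
\|Y-\bar Y\|_1+\|Z-\bar Z\|_1\le C[g]\epsilon^{1/4}.
\]
Test (A2) and \eqref{eq:pde} with Oleinik's function $\varphi(t)=\int_{t\wedge1}^1\bar{\bar Z}\dd s$, for which $\|\varphi\|\le C\epsilon^{-3/4}$. It depends on $x$ only through $n\cdot x$, so $\nabla^2\varphi=|n|^{-2}(n\otimes n)\Delta\varphi$. We obtain
\[
\int_0^1\!\!\int\bar Y\bar Z+\frac12\Big\|\nabla\int_0^1\bar Z\dd t\Big\|_2^2\le C[g]\epsilon^{1/4},
\]
and \eqref{eq:planar} follows.

\smallskip\noindent\emph{Step 4. The function $u=u^g$ is $L$-dissipative if $L\ge C_1$ and $\epsilon\le L^{-C_1}$.}
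The conditions on $m_\varphi$ follow from (A2), and from (A3) with $g'$ constant. Fix $I$, $\varphi$ and $q\ne0$, and put $\Phi(k)=q\cdot A(k)q$. Take a smooth $\chi$ supported in $\Phi(I)$, with $0\le\chi\le1$ and with derivatives bounded by powers of $L$. We choose it equal to $0$ within $L^{-10}$ of the endpoints and to $1$ beyond $2L^{-10}$.

Let $h=L^{-13}$ and $h_0=L^{-12}$. By a partition of unity, write $\varphi=\sum_i\varphi_i$, with $\varphi_i$ supported in a cylinder $(t_i,t_i+h^2)\times B_h(x_i)$ and $t_i\ge0$. We lift each cylinder to $\R^{d+1}$. For $s\in\R$, put
\[
\psi=\varphi_i\,\chi(s+q\cdot x),\qquad v_s(x)=\Phi^{-1}(s+q\cdot x).
\]

If $\psi\not\equiv0$, then $v_s$ is defined on $B_{h_0}(x_i)$. It coincides there with a periodic function $g'$ of $Lq\cdot x$ such that $[g']\le CL$. By uniqueness, $V=\rho^{g'}$ is also a function of $Lq\cdot x$. On this ball, both $V$ and the stationary function $v_s$ solve the scalar equation $\partial_tV=|q|^{-2}\Delta\Phi(V)$. Multiplying by an approximation of the sign of $\Phi(V)-\Phi(v_s)$ gives
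\[
\partial_t|V-v_s|\le|q|^{-2}\Delta|\Phi(V)-\Phi(v_s)|.
\]
Testing successively with $j$ nested cut-off functions, we get
\[
\sup_{t\le h^2}\|V_t-v_s\|_{L^1(B_h(x_i))}\le C_j(h/h_0)^{2j}.
\]
Apply (A3) with $v=u^{g'}(\cdot-t_i)$ and use \eqref{eq:planar}. For every $j$, with $C$ independent of $j$,
\[
\iint\big((u-v_s)_+\partial_t\psi+(A(u\vee v_s)-A(v_s)):\nabla^2\psi\big)\ge-L^C\big(\epsilon^{1/8}+C_jL^{-2j}\big).
\]

Integrate over $s$, which ranges in an interval of length $O(L^2)$. At fixed $x$, change variables by $s+q\cdot x=\Phi(k)$, and integrate by parts the terms containing $\chi'$ and $\chi''$. After summing over $i$, and for $j$ and $C_1$ large, this gives
\[
\iint\varphi\,\chi(\Phi(u))+\int\chi(\Phi(k))\big(m_\varphi\,q\cdot A'q-2q\cdot A'p_\varphi\big)\dd k\ge-\frac1{2L}.
\]
Replacing $\chi\circ\Phi$ by $\one_I$ increases the first term and changes the second by $O(L^{-8})$. Hence $D_\varphi(I,q)\ge-1/L$.

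\smallskip\noindent\emph{Conclusion.}
Take $L=\lfloor\epsilon^{-1/C_1}\rfloor$, $\delta=L^{-1/(d+10)}$ and $\tilde u=\rho^g$. By (A1), $J(t)$ differs from $\|u^g(t)-\rho^g_t\|_1$ by at most $C[g]\delta^{1/3}$. The theorem follows from \eqref{eq:J}.
\end{proof}

\section{Attractive gradient systems}

Occupation numbers take values in $\mathsf X=\{k\in\mathbb N:k\le K\}$, where $1\le K\le\infty$. Fix a window $W=\{-r_0,\dots,r_0\}^d$, a $\sigma$-finite measure space $(\Omega,\mathsf n)$, and maps $T_\omega:\mathsf X^W\to\mathsf X^W$ measurable in $\omega$. For an \emph{event} $e=(y,\omega)$, the map $T_e$ applies $T_\omega$ in $y+W$. Events occur according to a Poisson process with intensity $\mathsf n$ at each site. The generator is thus
\[
\cL F(\eta)=\sum_y\int\big[F(T_{(y,\omega)}\eta)-F(\eta)\big]\,\mathsf n({\rm d}\omega).
\]
We work on $\Z^d$ or on $\T_N^d=(\Z/N\Z)^d$. We write $\|\cdot\|_{\ell^1}$ for the $\ell^1$ norm, $\av{\cdot}$ for the average over $\T_N^d$, $\av{\cdot}_R(x)$ for the average over the ball $B_R(x)$, and $\eta(B)=\sum_{x\in B}\eta_x$. We make three hypotheses, with constants $\lambda,\Lambda>0$.

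\medskip\noindent\textbf{(H1) Attractiveness.} Each $T_\omega$ preserves the number of particles and the partial order, and $\|T_\omega\eta-\eta\|_{\ell^1}\le\Lambda$.

\medskip
If $\theta_x<K$, it follows that $T_e(\theta+\delta_x)=T_e\theta+\delta_{S_e(\theta,x)}$ for some site $S_e(\theta,x)$. This defines the motion of a \emph{second class particle} on top of $\theta$. For $z\ne0$, let $\sq(\theta,x,z)$ be the total rate of the events such that $S_e(\theta,x)=x+z$.

\medskip\noindent\textbf{(H2) Gradient condition.} For all such $\theta$ and $x$, $\sum_z\sq(\theta,x,z)\le\Lambda$ and $\sum_zz\,\sq(\theta,x,z)=0$.

\medskip\noindent\textbf{(H3) Ellipticity.} Let $x\ne y$ with $\theta_x,\theta_y<K$, and let $|z|=1$. The events such that $S_e(\theta,x)=x+z$ and $S_e(\theta,y)=y$ have total rate at least $\lambda$.

\medskip
The second part of (H2) says that the centre of mass of a finite configuration is a martingale. It holds whenever the currents are sums of discrete gradients. The hypotheses persist if one superposes any further dynamics that satisfies (H1) and (H2). Here are three families of examples.
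\begin{enumerate}
\item \emph{Zero-range processes with direction-dependent rates.} A particle jumps from $x$ to $x+z$, $z\in W$, at rate $g_z(\eta_x)$. The functions $g_z$ are non-decreasing and Lipschitz, with $g_z(0)=0$ and $\sum_zzg_z=0$. For $|z|=1$, their increments are at least $\lambda$. The case $g_z=p(z)g$ is the model of \cite{MMM}, under stronger assumptions on $p$ and $g$. One may add symmetric monotone jumps of bounded groups of particles.
\item \emph{Gradient misanthrope processes.} Here $K<\infty$, and a particle jumps from $x$ to a neighbour $y$ at rate $b(\eta_x,\eta_y)$. The rate is non-decreasing in its first argument and non-increasing in its second, with $b(0,\cdot)=b(\cdot,K)=0$. Moreover $b(i,j)-b(j,i)=g(i)-g(j)$, with $g$ strictly increasing. Detailed balance is not required.
\item \emph{Exclusion with rearrangements.} Add the following move to symmetric simple exclusion, at any rate. The particles in $y+W$ are removed and put back on the first sites of $y+W$, in a prescribed order or its image under $z\mapsto-z$, with equal probabilities.
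\end{enumerate}

Fix a finite $M\le K$. From now on, constants depend only on the dynamics and on $M$. Let $(U_x)$ be independent and uniform on $[0,1)$. Let $\zeta^{k,s}$ be the state at time $0$ of the process on $\Z^d$ started at time $-s$ from $(\lfloor k+U_x\rfloor)_x$. The same events and the same $U$ are used for all $k$ and $s$.

\begin{theorem}[Equilibria]\label{thm:eq}
Assume {\bf(H1)--(H3)}. There are $C,\alpha>0$ and random configurations $\xi^k$, non-decreasing in $k\in[0,M]$, such that $\E|\zeta^{k,s}_x-\xi^k_x|\le Cs^{-\alpha}$. The law $\nu_k$ of $\xi^k$ is the only stationary measure of density $k$ that is invariant and ergodic under translations.
\end{theorem}

Let $\eta^{<0}$ be the restriction of $\eta$ to the sites that precede $0$ in lexicographic order. Define
\begin{equation}\label{eq:a}
a(\eta)=\frac12\sum_{0\le i<\eta_0}\sum_z\sq(\eta^{<0}+i\delta_0,0,z)\,z\otimes z,\qquad A(k)=\int a\dd\nu_k .
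\end{equation}
In the first example, $a(\eta)=\frac12\sum_zg_z(\eta_0)\,z\otimes z$.

For $g:\T^d\to[0,M]$, let $g_x$ be the mean of $g$ over the cell $x/N+[0,1/N)^d$. The \emph{local equilibrium} $\vartheta^N_g$ is the law of $(\xi_x^{g_x})_{x\in\{0,\dots,N-1\}^d}$. As in \cite{MMM}, we use the Monge--Kantorovich distance $\|\mu-\mu'\|_{\Lip^*}$, which is the infimum of $\E\av{|\eta-\eta'|}$ over all couplings. Monotonicity in $k$ gives
\begin{equation}\label{eq:thetalip}
\|\vartheta^N_g-\vartheta^N_{g'}\|_{\Lip^*}\le\|g-g'\|_1 .
\end{equation}

\begin{theorem}[Hydrodynamic limit]\label{thm:main}
Assume {\bf(H1)--(H3)}, in any dimension $d\ge1$. Then $A$ is Lipschitz with $A'\ge\lambda$, and there are $C,\alpha>0$ such that the following holds. Let $\rho_0:\T^d\to[0,M]$ be Lipschitz, and let $\rho$ be the weak solution of \eqref{eq:pde}. Let $\mu_t^N$ be the law at time $tN^2$ of the process on $\T^d_N$, started from any law with finite mean mass. Then
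\begin{equation}\label{eq:main1}
\sup_{t\ge0}\|\mu_t^N-\vartheta^N_{\rho_t}\|_{\Lip^*}\le\|\mu_0^N-\vartheta^N_{\rho_0}\|_{\Lip^*}+C[\rho_0]N^{-\alpha}.
\end{equation}
Moreover, for every $t>0$ and every partition of $\T^d_N$ into boxes $B$ with sides between $L$ and $2L$,
\begin{equation}\label{eq:main2}
\|\mu_t^N-\vartheta^N_{\rho_t}\|_{\Lip^*}\le\frac1{N^d}\sum_B\E_{\mu^N_0}\Big|\sum_{x\in B}\big(\eta_x-(\rho_0)_x\big)\Big|
+C[\rho_0]\Big(\frac1L+\frac L{N\sqrt{t\wedge1}}\Big)^{\alpha}.
\end{equation}
\end{theorem}

\begin{remark}
By Theorem~\ref{thm:eq} and Lemma~\ref{lem:loc} below, $\xi^k_x$ agrees, up to a mean error $Cs^{-\alpha}$, with a function of the randomness within distance $s$ of $x$. Take $s=N^{1/4}$ and use \eqref{eq:thetalip}. Then $\vartheta^N_{\rho_t}$ is algebraically close to a product, over boxes of side about $\sqrt N$, of marginals of the measures $\nu_k$. Theorem~\ref{thm:main} therefore contains the law of large numbers for the empirical measure. When the $\nu_k$ are product measures, $\vartheta^N_{\rho_t}$ can be replaced by the usual local Gibbs measure.
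\end{remark}

\section{Stability properties}

In this section time is not rescaled. Unless stated otherwise, the process lives on $\T^d_N$ with $N$ large. A quantity is \emph{negligible} if it is smaller than every negative power of the large parameter.

\subsection{Microscopic stability and tagged discrepancies}

Let $\eta,\zeta$ be driven by the same events. Put $w=\eta-\zeta$ and $\theta=\eta\wedge\zeta$, so that $w^+=\eta-\theta$ and $w^-=\zeta-\theta$. By (H1), $\kappa_e:=T_e\eta\wedge T_e\zeta-T_e\theta$ is non-negative. The event $e$ acts by
\begin{equation}\label{eq:update}
w^\pm\longmapsto T_e(\theta+w^\pm)-T_e\theta-\kappa_e .
\end{equation}
Hence $\|w_t\|_{\ell^1}$ is non-increasing. The \emph{annihilation measure} $\cK$ on space-time puts mass $\kappa_e(x)$ at $(t,x)$ when $e$ occurs at time $t$. Its mass up to time $t$ equals the decrease of $\|w^+\|_{\ell^1}$.

We can follow individual discrepancies. Choose $p\le w^+$, consisting of particles $X_1,\dots,X_n$. At an event $e$, move each living particle $X_i$ to $S_e(\theta+\sum_{j<i}\delta_{X_j},X_i)$, where the sum is over living particles. The population becomes
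\[
\tilde p=T_e(\theta+p)-T_e\theta\le T_e\eta-T_e\theta.
\]
Then kill at each site as many particles as are needed to restore $p\le w^+$. The same construction applies to $w^-$, and to $\eta$ itself by taking $\zeta=0$. It has three properties.
\begin{itemize}
\item[\textbf{(P1)}] Living particles are discrepancies, and the counting measure of deaths is at most $\cK$.
\item[\textbf{(P2)}] Until its death, each particle is a martingale with bounded jumps. It jumps at total rate at most $\Lambda$, and to each neighbour at rate at least $\lambda$.
\item[\textbf{(P3)}] The increment $\tilde p-p$ has zero sum, is supported in one window, and has $\ell^1$ norm at most $2\Lambda$.
\end{itemize}
By (P2), $\lambda\le\frac12\sum_z\sq\,z\otimes z\le\Lambda'$ for some $\Lambda'$. The exponential martingale also gives
\begin{equation}\label{eq:disp}
\Pb\Big(\sup_{s\le t}|X_i(t_0+s)-X_i(t_0)|\ge r\Big)\le Ce^{-cr/\sqrt t}\qquad(t\ge1).
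\end{equation}

On $\Z^d$, the process is defined as the increasing limit of the processes started from finite configurations. By \eqref{eq:disp}, the limit is finite when the initial occupation numbers have bounded means.

\begin{lemma}[Locality]\label{lem:loc}
Consider two processes, each on a torus or on $\Z^d$, with initial occupation numbers at most $n$. If they share their initial data and their events in $B_r(x)$, then $\E|\eta_t(x)-\eta'_t(x)|\le Cn^2t^de^{-cr/\sqrt t}$ for $t\ge1$.
\end{lemma}

\begin{proof}
Remove the initial particles outside $B_{r/2}(x)$. They are discrepancies, so by \eqref{eq:disp} this changes the mean occupation of $x$ by at most $Cnt^{d/2}e^{-cr/\sqrt t}$. The two truncated processes have at most $Cnr^d$ particles, and they coincide until one of these approaches $\partial B_r(x)$. Use \eqref{eq:disp} again.
\end{proof}

\subsection{Annihilation on the diffusive time scale}

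Let $Q_R=(0,20R^2]\times B_{20R}$, with $R\le N/50$. We begin with a crude bound for a single pair.

\begin{lemma}\label{lem:pair}
There is $\gamma<\infty$ such that $\E\cK(Q_R)\ge cR^{-\gamma}$ whenever $R$ is large and $w_0^\pm(B_R)\ge1$.
\end{lemma}

\begin{proof}
Tag one discrepancy of each sign, at $X$ and $Y$. Until the first death, $Z=(X,Y)$ is a martingale with bounded jumps and rates. By (H3), its covariance is uniformly elliptic in $\R^{2d}$.

Let $\varrho=|X_0-Y_0|$. Let $z(t)$, $t\le\varrho^2$, be the straight path from $Z_0$ to $(Y_0+(X_0-Y_0)/4,\,Y_0)$. Put $\chi=(1-100|z-z(t)|^2/\varrho^2)_+$. For any matrix $b$ within the ellipticity bounds,
\[
\varrho^2(\partial_t+b:\nabla^2)\chi^4\ge c\chi^2(1-\chi)-C\chi^3\ge-C'\chi^4 .
\]
By Taylor's formula, the drift of $e^{C't/\varrho^2}\chi^4(t,Z_t)$ is at least $-C\varrho^{-3}$. Let $\varrho\ge\varrho_0$, a large constant. By optional stopping, with probability at least $c$, the pair stays within $\varrho/10$ of $z(t)$ until time $\varrho^2$ or until a death. If no death occurs, the distance $|X-Y|$ has been halved.

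Repeat this until the distance is below $\varrho_0$. By (H3), with probability at least $c$, a death then occurs within unit time, at the latest when $X$ steps onto $Y$. There are at most $\log_2(2R)+1$ stages, and they all take place in $Q_R$.
\end{proof}

For many particles we use an equation for their coarse-grained density. Fix a smooth probability density $\psi$ supported in $(0,1)\times B_1$ and bounded below on $[\frac14,\frac34]\times B_{1/2}$. Let $\psi_\ell(t,x)=\ell^{-d-2}\psi(t/\ell^2,x/\ell)$. For a tagged population $p$, and for continuous variables $(t,x)$, put
\[
P(t,x)=\int_0^\infty\sum_y\psi_\ell(s-t,y-x)\,p_s(y)\dd s .
\]

\begin{lemma}\label{lem:coarse}
Suppose that $p_0$ has $n$ particles. Then
\[
\partial_tP-\nabla^2:\mathbb A=S-D+\cE,\qquad\lambda P\le\mathbb A\le\Lambda'P .
\]
Here $\mathbb A$ is smooth, $S(t,x)=\sum_y\psi_\ell(-t,y-x)p_0(y)$, and $D$ is the mollified counting measure of deaths. If $U$ is the product of a time interval of length $O(R^2)$ and a set of volume $O(R^d)$, then
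\[
\big(\E\|\cE\|_{L^1(U)}^2\big)^{1/2}\le C\big(nR^2\ell^{-3}+\sqrt n\,(R/\ell)^{2+d/2}\big).
\]
\end{lemma}

\begin{proof}
We have $\partial_tP=S+\int\sum_y\psi_\ell(s-t,y-x)\dd p_s(y)$. Split ${\rm d}p$ into deaths, the compensator of the moves, and a martingale. By (P2) and Taylor's formula, the compensator contributes $\nabla^2:\mathbb A$, where $\mathbb A$ is defined as $P$ is, with each particle weighted by $\frac12\sum_z\sq\,z\otimes z$. The Taylor remainder has $L^1({\rm d}x)$ norm at most $Cn\ell^{-3}$.

Let $\cE'$ be the martingale contribution. By (P3), each event changes it by at most $C\ell^{-d-3}$. An event contributes only if it moves a tagged particle near $x$. Hence
\[
\E\,\cE'(t,x)^2\le C\ell^{-2d-6}\,\E\int_{t}^{t+\ell^2}p_s(B_{2\ell}(x))\dd s,
\qquad\E\int\cE'(t,x)^2\dd x\le Cn\ell^{-d-4},
\]
where $p_s=0$ for $s<0$. We conclude by Cauchy--Schwarz.
\end{proof}

\begin{proposition}[Annihilation]\label{prop:ann}
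There are $\beta,c,R_0>0$ such that, for all initial configurations and all $R_0\le R\le N/50$,
\begin{equation}\label{eq:ann}
\E\cK(Q_R)\ge c\big(\min\{w_0^+(B_R),\,w_0^-(B_R),\,R^d\}-R^{d-\beta}\big).
\end{equation}
On the whole torus,
\begin{equation}\label{eq:anntorus}
\E\cK\big((0,CN^2]\times\T^d_N\big)\ge c\big(\min\{w_0^+(\T^d_N),\,w_0^-(\T^d_N),\,N^d\}-CN^{d-\beta}\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $n$ be the integer part of the minimum in \eqref{eq:ann}. Consider the statement
\begin{quote}
$\mathcal P(\gamma)$: there is $\beta\in(0,\frac1{10}]$ such that $\E\cK(Q_R)\ge cnR^{-\gamma}$ whenever $R$ is large and $n\ge R^{d-\beta}$.
\end{quote}
It holds for some $\gamma$ by Lemma~\ref{lem:pair}, since $n\le R^d$. We show that $\mathcal P(\gamma)$ implies $\mathcal P((\gamma-\frac1{10})_+)$, with $\beta/2$ in place of $\beta$. Finitely many steps then give $\mathcal P(0)$, and hence \eqref{eq:ann}.

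Suppose that $\delta:=n/R^d\ge R^{-\beta/2}$. Tag $n$ discrepancies of each sign in $B_R$. Let $P^\pm$ be their coarse-grained densities at scale $\ell=R^{9/10}$. By Lemma~\ref{lem:coarse}, the errors $\cE^\pm$ have mean $L^1$ norm at most $CnR^{-1/5}$ on the cylinder $\mathcal Q$ of Lemma~\ref{lem:A}(a). Let $c_0$ be the constant of that lemma.

If $\Pb(\cK(Q_R)>c_0n/2)\ge1/4$, there is nothing more to prove. Otherwise, by (P1), Markov's inequality and \eqref{eq:disp}, the following both hold with probability at least $1/2$:
\begin{itemize}
\item $\|D^\pm\|_{L^1(\mathcal Q)}+\|\cE^\pm\|_{L^1(\mathcal Q)}\le c_0n$;
\item before time $12R^2$, no tagged particle moves by more than $\ell\log^2R$ within a time $\ell^2$.
\end{itemize}
On this event we apply Lemma~\ref{lem:A}(a) pathwise. Each of $P^+$ and $P^-$ is at least $c_0\delta$ on three quarters of $Q'=(10R^2,11R^2)\times B_R$. So both are at least $c_0\delta$ on half of $Q'$.

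Let $(t,x)$ be such a point. At some time in $(t,t+\ell^2)$, at least $c\delta\ell^d$ positive tagged particles lie in $B_\ell(x)$. At time $t$ they were alive and in $B_{\ell'}(x)$, where $\ell'=2\ell\log^2R$. The same is true of the negative ones. Thus
\[
\iint_{Q'}\Pb\Big(w_t^+(B_{\ell'}(x))\wedge w_t^-(B_{\ell'}(x))\ge c\delta\ell^d\Big)\dd t\dd x\ge\frac{|Q'|}4 .
\]
For large $R$ we have $c\delta\ell^d\ge2(\ell')^{d-\beta}$. So the Markov property and $\mathcal P(\gamma)$ apply in the cylinder $(t,x)+Q_{\ell'}\subset Q_R$. Integrating over $Q'$ gives
\[
|Q_{\ell'}|\,\E\cK(Q_R)\ge\iint_{Q'}\E\cK\big((t,x)+Q_{\ell'}\big)\dd t\dd x\ge c\,\delta\ell^d(\ell')^{-\gamma}R^{d+2}.
\]
Therefore $\E\cK(Q_R)\ge cn(R/\ell')^2(\ell/\ell')^d(\ell')^{-\gamma}\ge cnR^{1/10-\gamma}$, as required.

For \eqref{eq:anntorus}, run the same step once more, starting from $\mathcal P(0)$, with $R=dN$. Tag particles anywhere on the torus, and extend $P^\pm$ and $\cK$ periodically. The ball $B_R$ then contains a period cell, and $Q_R$ covers the torus a bounded number of times. Only the constants change.
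\end{proof}

From now on, $\beta\in(0,\frac1{10}]$ may decrease from one statement to the next.

\begin{corollary}\label{cor:three}
\mbox{}
\begin{enumerate}
\item[(i)] For $R_0\le R\le N/50$,
\[
\int_0^t\E\big\langle\min\{\av{w_s^+}_R,\av{w_s^-}_R,1\}\big\rangle\dd s\le C\big(tR^{-\beta}+R^2\av{|w_0|}\big).
\]
\item[(ii)] If $w_0$ has zero sum, is supported in a ball of radius $L$, and satisfies $\|w_0\|_{\ell^1}\le L^d$, then
\[
\E\|w_t\|_{\ell^1}\le CL^d\Big(\frac1L+\frac{L^2}{t\wedge N^2}\Big)^\beta .
\]
\item[(iii)] If $\av{\eta_0},\av{\zeta_0}\le M+1$, then $\E\av{|w_t|}\le C(e^{-ct/N^2}+|\av{w_0}|+N^{-\beta})$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), integrate \eqref{eq:ann} over the space-time translates of $Q_R$. The total mass of $\cK$ is at most $\|w_0\|_{\ell^1}$. For (iii), iterate \eqref{eq:anntorus}, using $2\min\{\av{w^+},\av{w^-}\}=\av{|w|}-|\av{w}|$.

For (ii), we may assume that $L$ is large and that the ball is centred at $0$. Let $m(t)=\E\|w_t^+\|_{\ell^1}$. Apply (P2) to a periodic function comparable to $|x|^2$ with bounded Hessian. This gives
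\[
\E\sum_x|x|^2|w_t(x)|\le CL^{d+2}+C\int_0^tm .
\]
Let $c\le1$ be the constant in \eqref{eq:ann}. For a large constant $b\ge40$, put
\[
t_i=b^iL^2,\qquad R_i=(t_{i+1}/40)^{1/2}\ge L,\qquad m_i=(1-c/2)^iL^d.
\]
Suppose that $m(t_j)\le m_j$ for $j\le i$. The second moment at time $t_i$ is then at most $Ct_im_i$, with $C$ independent of $b$. So the mean mass outside $B_{R_i}$ is at most $Cm_i/b\le m_i/4$. By \eqref{eq:ann},
\[
m(t_{i+1})\le(1-c)m(t_i)+c\big(m_i/4+R_i^{d-\beta}\big)\le m_{i+1},
\]
provided that $R_i\le N/50$ and $R_i^{d-\beta}\le m_i/4$. The last condition holds as long as $b^i\le c'L^{\beta/d}$. Since $m$ is non-increasing, (ii) follows.
\end{proof}

\subsection{Concentration}

\begin{proposition}\label{prop:conc}
Let $\eta_0$ be deterministic with $\av{\eta_0}\le M+1$. If $|F(\eta)-F(\zeta)|\le\av{|\eta-\zeta|}$ for all $\eta,\zeta$, then
\[
\Var F(\eta_t)\le C(1+t/N^2)N^{-\beta}.
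\]
\end{proposition}

\begin{proof}
The function $F_s=e^{s\cL}F$ satisfies the same Lipschitz bound. By orthogonality of martingale increments, we may therefore assume that $t\le N^2$. We have
\begin{equation}\label{eq:var}
\Var F(\eta_t)=\int_0^t\E\sum_y\int\big[F_{t-s}(T_{(y,\omega)}\eta_s)-F_{t-s}(\eta_s)\big]^2\,\mathsf n({\rm d}\omega)\dd s .
\end{equation}
By (P2), the events that change $\eta_s$ have total rate at most $CN^d$.

\smallskip\noindent\emph{Dimension $d\ge3$.} The increment in \eqref{eq:var} is at most $\Lambda N^{-d}$. So the variance is at most $CN^{2-d}$.

\smallskip\noindent\emph{Dimension $d=1$.} An event amounts to a bounded number of relocations of one particle inside a window. Consider the two discrepancies created by one relocation. Let $Z$ be the difference of their lifted positions, stopped at their death time $\sigma$. By (H3), the time that they spend alive with $|Z|\le4r_0$ has bounded mean. Elsewhere $|Z|$ has no drift, so $\E|Z|\le C$ at every stopping time.

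Let $\sigma_r$ be the first time at which $|Z|\ge r$. Then $\Pb(\sigma_r<\sigma)\le C/r$. By ellipticity, $\E(\sigma\wedge\sigma_r)\le C\E Z^2_{\sigma\wedge\sigma_r}\le Cr$. Taking $r=\sqrt s$ gives $\Pb(\sigma>s)\le C(1+s)^{-1/2}$. The increment in \eqref{eq:var} is thus at most $CN^{-1}(1+t-s)^{-1/2}$, and the variance is at most $CN^{-1}\log N$.

\smallskip\noindent\emph{Dimension $d=2$.} We resample whole blocks of events. In this part, $\lesssim$ hides powers of $\log N$ and negligible terms. Put $r=N^{9/10}$ and $r'=r\log^2N$. Cut $[0,t]$ into slabs at the times $t_j=jr^2$, and cut the torus into boxes $B$ with sides between $r$ and $2r$ and centres $x_B$. There are $O((N/r)^4)$ blocks $(j,B)$. Put
\[
h_{j,B}=r^{-2}\,\eta_{t_j}(B_{2r'}(x_B)).
\]
Outside an event of negligible probability, no particle moves by more than $r'$ during any interval $[t_j,t_j+r^2]$.

We first show that
\begin{equation}\label{eq:UI}
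(r/N)^4\sum_{j,B}\E h_{j,B}^{3/2}\lesssim1,
\end{equation}
which is obvious when $K<\infty$. Tag all the particles of $\eta$, and coarse-grain at scale $\ell=10r'$. There are no deaths. By Lemmas~\ref{lem:coarse} and~\ref{lem:A}(b), the space-time average of $P^{3/2}$ has bounded expectation. On the event above, $h_{j,B}\lesssim P$ on the set $(t_j-\ell^2/2+(0,r^2))\times B$. These sets are disjoint, so \eqref{eq:UI} follows.

Decompose $F(\eta_t)$ into martingale increments over the slabs, and apply the Efron--Stein inequality to the boxes in each slab. This gives $\Var F(\eta_t)\le\sum_{j,B}\E V_{j,B}$. Here $V_{j,B}$ is the variance of $F_{t-t'}(\eta_{t'})$ with respect to the events of the block, averaged over the other events of the slab, and $t'$ is the end of the slab. We bound it in two ways.

First, the Poincar\'e inequality for Poisson processes bounds a variance by the integrated mean square effect of inserting one point \cite[Chapter~18]{LP}. Inserting an event has an effect of at most $\Lambda N^{-2}$, and no effect unless it moves a particle. Hence
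\begin{equation}\label{eq:V1}
V_{j,B}\lesssim(r/N)^4h_{j,B}.
\end{equation}

Second, let $\beta$ be as in Corollary~\ref{cor:three}(ii), and put $H=N^{\beta/40}$. Suppose that $h_{j,B}\le H$ and $t-t'\ge N^{19/10}$, and resample the block. The resulting difference at time $t'$ has zero sum. Outside a negligible event, it is supported in $B_{r'}(x_B)$ by Lemma~\ref{lem:loc}, and its $\ell^1$ norm is at most $2Hr^2$. Corollary~\ref{cor:three}(ii), with $L=r'\sqrt{2H}$, gives
\[
V_{j,B}\lesssim(r/N)^4H^2N^{-\beta/10}.
\]

Use this bound where it applies, and \eqref{eq:UI} and \eqref{eq:V1} elsewhere. We obtain
\[
\Var F(\eta_t)\lesssim H^2N^{-\beta/10}+H^{-1/2}+HN^{-1/10},
\]
which is a negative power of $N$.
\end{proof}

\section{Consistency}

We now prove Theorems~\ref{thm:eq} and~\ref{thm:main}, in six steps.

\subsection{Step 1. The microscopic flux}

Let $\cL\eta$ denote the vector of drifts of the occupation numbers. By definition of $\sq$,
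\begin{equation}\label{eq:add}
\cL(\theta+\delta_x)-\cL\theta=\sum_z\sq(\theta,x,z)(\delta_{x+z}-\delta_x).
\end{equation}
Add the particles of $\eta$ one at a time, in lexicographic order. This can be done separately in the window of each event, and hence also on the torus. Let $a_x(\eta)$ be the translate to $x$ of the local function \eqref{eq:a}. By (H2) and Taylor's formula,
\begin{equation}\label{eq:flux}
N^2\big\langle\varphi(\cdot/N)\,\cL\eta\big\rangle=\big\langle\nabla^2\varphi(\cdot/N):a_\cdot(\eta)\big\rangle+O\big(N^{-1}\|\nabla^3\varphi\|_\infty\av\eta\big).
\end{equation}

For finite configurations on $\Z^d$,
\[
a(\eta)=\frac12\sum_zz\otimes z\,\big(\cL(\eta^{<0}+\eta_0\delta_0)-\cL\eta^{<0}\big)_z,
\qquad\sum_xa_x(\eta)=\frac12\sum_xx\otimes x\,(\cL\eta)_x .
\]
With \eqref{eq:add}, the first identity shows that the local function $a$ is Lipschitz. The second shows that adding a particle increases $\sum_xa_x$ by a matrix between $\lambda$ and $\Lambda'$. This last property is local, so on the torus
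\begin{equation}\label{eq:ell}
\lambda\av{\eta-\zeta}\le\av{a(\eta)-a(\zeta)}\le\Lambda'\av{\eta-\zeta}\qquad\text{if }\eta\ge\zeta .
\end{equation}

\subsection{Step 2. An intermediate scale}

From now on, time on $\T_N^d$ is measured in units of $N^2$. Let $\beta$ be admissible in Corollary~\ref{cor:three} and Proposition~\ref{prop:conc}. Put
\[
\kappa=\frac\beta{2d+4},\qquad\tau=N^{-\kappa},\qquad R=\tau N,\qquad T=\log^2N .
\]
Let $\pi_g$ be the law of $(\lfloor g_x+U_x\rfloor)_x$, and let $\pi_{g,t}$ be its evolution after time $t$. A \emph{prepared process} is one started from this configuration, for some $g:\T^d\to[0,M]$, and run for a time at most $T$. It is \emph{flat} if $g$ is constant. By comparison with a flat process, $\E\eta_t(x)\le M$.

For a prepared process, Proposition~\ref{prop:conc} and the Efron--Stein inequality in the variables $U_x$ give
\[
\Var\av{\eta_t}_R(x)\le C\tau^{-2d}\big(TN^{-\beta}+N^{-d}\big)\le C\tau^2.
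\]
Let $\eta,\zeta$ be prepared processes, possibly started at different times, and driven by the same events. Put $u=\E\av\eta_R$ and $v=\E\av\zeta_R$. With $Y=\av{w^+}_R\wedge\av{w^-}_R$, we have
\[
\av{w^\pm}_R=(\av w_R)_\pm+Y,\qquad Y\le(M+1)(Y\wedge1)+(\av\eta_R-M)_+ .
\]
So Corollary~\ref{cor:three}(i) gives, on any time interval $J$ where both processes are defined,
\begin{equation}\label{eq:key}
\int_J\big\langle\big|\E\av{w^\pm_t}_R-(u-v)_\pm\big|\big\rangle\dd t\le C\tau(|J|+\tau).
\end{equation}
Thus the density of microscopic discrepancies is determined by the mean profiles.

\subsection{Step 3. Construction of the equilibria}

\begin{proof}[Proof of Theorem~\ref{thm:eq}]
Let $s$ be large, $s\le s'\le2s$, and $N=\lfloor s^{1/(2-\kappa)}\rfloor$. Consider on $\T^d_N$ the two flat processes of density $k$ started at the microscopic times $-s$ and $-s'$. Apply \eqref{eq:key} with $u=v=k$ and $J=[-\tau,0]$. By contraction and translation invariance, the processes differ at time $0$ by at most $C\tau$ per site in mean. Lemma~\ref{lem:loc} transfers this bound to $\Z^d$. Summing over dyadic values of $s$, we find that $\zeta^{k,s}$ converges to a limit $\xi^k$, with
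\begin{equation}\label{eq:rate}
\E|\zeta^{k,s}_x-\xi^k_x|\le Cs^{-\kappa/(2-\kappa)}.
\end{equation}

The limit has density $k$ and is monotone in $k$. It is ergodic, being a translation covariant function of independent, identically distributed data. For a translation invariant pair on $\Z^d$, $\E|w_t(0)|$ is non-increasing, by approximation with large tori. Since the dynamics maps the law of $\zeta^{k,s}$ to that of $\zeta^{k,s+t}$, the measure $\nu_k$ is stationary.

For uniqueness, couple two stationary ergodic processes of density $k$, with independent initial data. Approximating by tori at fixed $R$ and $t$, Corollary~\ref{cor:three}(i) holds on $\Z^d$, with expectations in place of spatial averages. By stationarity and ergodicity, the averages of both processes over $B_R$ converge to $k$ in $L^1$, uniformly in time. Letting $t\to\infty$ and then $R\to\infty$ gives $\E|w_t(0)|\to0$. So the two laws coincide.
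\end{proof}

Let $\zeta^k$ be the flat process of density $k$ on $\T^d_N$, started at time $0$. For $\tau\le t\le T$, compare it by \eqref{eq:key} with the flat process started at time $t-\tau$. With Lemma~\ref{lem:loc} and \eqref{eq:rate}, we get
\begin{equation}\label{eq:flat}
|\E a(\zeta^k_t)-A(k)|\le C\tau .
\end{equation}
Letting $N\to\infty$ in \eqref{eq:ell} now gives $\lambda\le A'\le\Lambda'$.

\subsection{Step 4. Closure of the flux}

Let $\eta$ be a prepared process started at time $0$. Apply \eqref{eq:key} to $\eta$ and $\zeta^k$, and sum over $k$ in a grid of mesh $\sqrt\tau$ in $[0,M]$. At each $(t,x)$, keep the grid point $k(t,x)$ nearest to the deterministic number $u(t,x)$. This gives
\[
\int_0^T\frac1{N^d}\sum_x\E\big\langle|\eta_t-\zeta_t^{k(t,x)}|\big\rangle_R(x)\dd t\le CT\sqrt\tau .
\]
The function $a$ is local and Lipschitz, and the sites near the boundary of $B_R(x)$ contribute $O(1/R)$ in mean. So \eqref{eq:flat} yields
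\begin{equation}\label{eq:closure}
\int_0^T\big\langle\big|\E\av{a(\eta_t)}_R-A(u)\big|\big\rangle\dd t\le CT\sqrt\tau .
\end{equation}

\subsection{Step 5. The abstract assumptions}

Start $\eta$ from $\pi_g$. Let $u^g(t,\cdot)$ be the step function equal to $\E\av{\eta_t}_R(x)$ on the cell of $x$. We check (A1)--(A3) with $\epsilon=\tau^{1/3}$, for large $N$.

\smallskip\noindent\textbf{(A1).} The statements on constants and on $u^g(0)$ are clear. For a lattice translation, couple the processes started from $g$ and $g(\cdot+h)$ through the same $U$ and the same events, and use contraction. A general translation costs a further $C[g]/N$. By \eqref{eq:flux}, the mollification of $u^g$ at a scale $\delta\ge1/N$ has time derivative $O(\delta^{-2})$. Taking $\delta=|t-t'|^{1/3}\vee N^{-1}$ gives the bound in time.

\smallskip\noindent\textbf{(A2).} Integrate \eqref{eq:flux} in time and take expectations. Replacing $\eta$ and $a$ by their averages over balls of radius $R$, and sums by integrals, costs $CT\tau\|\varphi\|$. Then use \eqref{eq:closure}.

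\smallskip\noindent\textbf{(A3).} Start $\zeta$ from $\pi_{g'}$ at time $s$. By \eqref{eq:update}, the drift of $w^+$ is at most $\cL\eta-\cL\theta$. So, for $\varphi\ge0$ supported in $(s,T)\times\T^d$, \eqref{eq:flux} gives
\[
\iint\Big(\E\av{w^+}_R\,\partial_t\varphi+\E\av{a(\eta)-a(\theta)}_R:\nabla^2\varphi\Big)\ge-CT\tau\|\varphi\|.
\]
By \eqref{eq:key}, we may replace $\E\av{w^+}_R$ by $(u-v)_+$. On the deterministic set $\{u\ge v\}$, replace $\theta$ by $\zeta$. The error is controlled by $\E\av{w^-}_R$, whose integral over this set is $O(T\tau)$ by \eqref{eq:key}. On the complement, replace $\theta$ by $\eta$ in the same way. Applying \eqref{eq:closure} to both processes gives (A3), with error $CT\sqrt\tau\|\varphi\|\le\epsilon\|\varphi\|$.

\smallskip
Theorem~\ref{thm:abs} now gives, for some $\alpha>0$,
\begin{equation}\label{eq:mean}
\sup_{t\le T-1}\|u^{\rho_0}(t)-\rho_t\|_1\le C[\rho_0]N^{-\alpha}.
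\end{equation}

\subsection{Step 6. Synthesis of the errors}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We allow $\alpha$ to decrease from line to line. We first claim that
\begin{equation}\label{eq:short}
\|\pi_{g,t}-\vartheta^N_g\|_{\Lip^*}\le C\big([g]\tau^{1/3}+(tN^2)^{-\kappa/2}\big)\qquad(N^{-2}\le t\le\tau).
\end{equation}
Use the same randomness in $\{0,\dots,N-1\}^d$ for the torus and for $\Z^d$, and put $r=\sqrt\tau N\log^2N$. The sites within distance $r$ of the boundary form a fraction $O(r/N)$. Let $x$ be any other site, and let $k_\pm$ be the extreme values of $g_y$ over $y\in B_r(x)$.

By Lemma~\ref{lem:loc} and monotonicity, the occupation of $x$ on the torus lies between $\zeta_x^{k_-,tN^2}$ and $\zeta_x^{k_+,tN^2}$, up to a negligible error. So does $\zeta_x^{g_x,tN^2}$. The mean gap between these bounds is $k_+-k_-\le C[g]r/N$. With \eqref{eq:rate}, this proves \eqref{eq:short}.

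Next we claim that
\begin{equation}\label{eq:all}
\|\pi_{\rho_0,t}-\vartheta^N_{\rho_t}\|_{\Lip^*}\le C[\rho_0]N^{-\alpha}\qquad(t\ge\tau).
\end{equation}
Suppose first that $t\le T-1$. Let $g$ be $\rho_t$ mollified at scale $\tau^{1/6}$. Then $[g]\le C\tau^{-1/6}$ and $\|g-\rho_t\|_1\le[\rho_0]\tau^{1/6}$. Start a second process from $\pi_g$ at time $t-\tau$. By \eqref{eq:mean} and (A1), both mean profiles are within $C[\rho_0]N^{-\alpha}$ of $\rho_t$ throughout $J=[t-\tau,t]$. So \eqref{eq:key} and contraction give
\[
\|\pi_{\rho_0,t}-\pi_{g,\tau}\|_{\Lip^*}\le C[\rho_0]N^{-\alpha}.
\]
We conclude by \eqref{eq:short} and \eqref{eq:thetalip}.

If $t>T-1$, start a flat process of density $\bar\rho=\int\rho_0$ at time $t-(T-1)$. The total densities of the two processes differ by $O(N^{-d/2})$ in mean. By Corollary~\ref{cor:three}(iii), the processes are within $CN^{-\beta}$ of each other at time $t$. By the previous case, the flat one is within $CN^{-\alpha}$ of $\vartheta^N_{\bar\rho}$. Finally, $\|\rho_t-\bar\rho\|_1$ is negligible. This proves \eqref{eq:all}.

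By contraction and \eqref{eq:thetalip},
\begin{multline*}
\|\mu^N_t-\vartheta^N_{\rho_t}\|_{\Lip^*}\le\|\mu^N_0-\vartheta^N_{\rho_0}\|_{\Lip^*}+\|\vartheta^N_{\rho_0}-\pi_{\rho_0,\tau}\|_{\Lip^*}\\
+\|\pi_{\rho_0,t+\tau}-\vartheta^N_{\rho_{t+\tau}}\|_{\Lip^*}+\|\rho_{t+\tau}-\rho_t\|_1 .
\end{multline*}
With \eqref{eq:short} and \eqref{eq:all}, this gives \eqref{eq:main1}.

For \eqref{eq:main2}, we may assume that $tN^2\ge L^2$. By \eqref{eq:short} and \eqref{eq:all}, it suffices to compare $\mu_t^N$ with $\pi_{\rho_0,t}$. Sample $\eta\sim\mu_0^N$ and $\zeta\sim\pi_{\rho_0}$. Add or remove particles of $\eta$ until it has the same mass as $\zeta$ in every box. The mean cost is at most the first term of \eqref{eq:main2} plus $CL^{-d/2}$.

Then replace $\eta$ by $\zeta$, one box at a time. Each replacement is a perturbation with zero sum, of diameter $O(L)$ and of $\ell^1$ norm $O(L^d)$. Apply Corollary~\ref{cor:three}(ii) to each of them, and sum over the $O((N/L)^d)$ boxes.
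\end{proof}

\appendix

\section{Estimates for non-divergence equations}

Let $b(t,x)$ be smooth, with $\lambda\le b\le\Lambda'$, and put $\mathcal Av=\partial_tv+b:\nabla^2v$. We use two results of Krylov, for $v\in W^{1,2}_{d+1}((0,2)\times B_1)$. Their constants depend only on $d,\lambda,\Lambda'$.
\begin{itemize}
\item[\textbf{(K1)}] If $v\le0$ on the lateral boundary and at $t=2$, then $\sup v\le C\|(\mathcal Av)_-\|_{L^{d+1}}$ \cite{Kry76}.
\item[\textbf{(K2)}] There is $\gamma>0$ such that, if $v\ge0$ and $\mathcal Av\le0$, then
\[
\big|\{\mathcal Av\le-1\}\cap\big((1,2)\times B_1\big)\big|\le C\,v(0,0)^\gamma .
\]
This is \cite[Theorem~4.1]{Kry12}; see also \cite{FS,Lin}.
\end{itemize}
We need them in dual form.

\begin{lemma}\label{lem:A}
Let $P\ge0$ and $\mathbb A$ be smooth, with $\lambda P\le\mathbb A\le\Lambda'P$.
\begin{enumerate}
\item[(a)] Suppose that $\partial_tP-\nabla^2:\mathbb A=S+F$ on $\mathcal Q=(-R^2,18R^2)\times B_{5R}$. Suppose also that $S\ge0$, with integral at least $n$ over $(-R^2,0)\times B_{2R}$. There is $c_0=c_0(d,\lambda,\Lambda')>0$ such that, if $\|F\|_{L^1(\mathcal Q)}\le c_0n$, then $P\ge c_0nR^{-d}$ on at least three quarters of $Q'=(10R^2,11R^2)\times B_R$.
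\item[(b)] Suppose that $\partial_tP-\nabla^2:\mathbb A=F$ on $(-N^2,2N^2)\times(\R/N\Z)^d$, and that $P$ vanishes initially. Then
\[
\Big(N^{-d-2}\iint P^{1+1/d}\Big)^{d/(d+1)}\le CN^{-d}\|F\|_{L^1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Replace $P$ by $P+\delta$ and $\mathbb A$ by $\mathbb A+\lambda\delta I$, and let $\delta\to0$ at the end. We may then write $\mathbb A=bP$ with $b$ smooth. By scaling, take $R=N=1$.

(a) Let $\Gamma\subset Q'$ with $|\Gamma|\ge|Q'|/4$. Solve $\mathcal Av=-\one_\Gamma$ on $\mathcal Q$, with zero lateral and terminal data. Then $0\le v\le C$. Apply (K2) in the cylinders $(t_0,t_0+18)\times B_3(x_0)$. This gives $v\ge c$ on $(-1,0)\times B_2$. Now integrate by parts. The initial and lateral terms have the favourable sign, since $P,v\ge0$. Hence
\[
\iint_\Gamma P\ge\iint_{\mathcal Q}v(S+F)\ge(c-Cc_0)n .
\]
For small $c_0$, this is impossible when $\Gamma=\{P<c_0n\}\cap Q'$. So that set has measure less than $|Q'|/4$.

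(b) Let $f\ge0$ be smooth and periodic, and solve $\mathcal Av=-f$ with $v(2)=0$. On a ball of large radius $\varrho$ around $x_0$, apply (K1), rescaled, to
\[
v-\varrho^{-2}\|v\|_\infty\big(|x-x_0|^2+2d\Lambda'(2-t)\big).
\]
This gives $\|v\|_\infty\le C_\varrho\|f\|_{L^{d+1}}+C\varrho^{-2}\|v\|_\infty$, and hence $\|v\|_\infty\le C\|f\|_{L^{d+1}}$. Since $\iint Pf=\iint vF$, the claim follows by duality.
\end{proof}

\end{document}
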